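\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\h}{\mathfrak{h}}
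\newcommand{\Sew}{\mathrm{Sew}}

\begin{document}

\title[Twisted Verlinde formula for arbitrary automorphisms]{Twisted Verlinde formula for arbitrary automorphisms and arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a strongly rational vertex operator algebra $V$, the $S$-matrix of orbifold theory is constructed for every automorphism of $V$, semisimple or not. A twisted Verlinde formula is proved for conformal blocks on a pointed compact Riemann surface of any genus with any monodromy in $\Aut(V)$. In particular, the fusion rules between $g_1$-twisted and $g_2$-twisted modules are determined for any two automorphisms $g_1,g_2$. They were known when $g_1$ and $g_2$ generate a finite group. Applications to affine and holomorphic vertex operator algebras are given.
\end{abstract}
\maketitle

\section{Introduction}

The Verlinde formula \cite{V} expresses the fusion rules of a rational conformal field theory through the modular transformations of its characters. For a strongly rational vertex operator algebra $V$ it is a theorem of Huang \cite{H1}. By factorization \cite{DGT,Gu}, it also gives the dimensions of the spaces of conformal blocks in every genus.

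A version for twisted modules was found in \cite{BFS} for an automorphism of order two, and Dong and Lin \cite{DL} proved it for automorphism groups of prime order. It was then extended to cyclic groups \cite{JS} and to $C_p\times C_p$ \cite{J}. The strongest result known to us is due to Gu and Jiang \cite{GJ}, who determine the fusion rules for every finite group. Their formula contains $2$-cocycles, as does the categorical formula of Deshpande and Mukhopadhyay \cite{DeM}. The paper \cite{DeM} also contains a formula in higher genus, for affine Lie algebras and finite groups preserving a Borel subalgebra.

In all these results the automorphisms generate a finite group. This is a serious restriction even for automorphisms of finite order. For instance, the affine vertex operator algebras of type $\mathfrak{sl}_2$ have automorphisms of orders $2$ and $3$ that generate $PSL_2(\Z)$. The fixed point subalgebra of an infinite group is in general not rational, so the method of \cite{DL,GJ} is not available. The tensor product theory for infinite groups is listed as an open problem in \cite{DH}.

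In this paper we remove every hypothesis on the automorphisms and on the genus. We construct a unitary $S$-matrix for each $g\in\Aut(V)$ (Theorem \ref{modular}). For a surface of genus $\ell$ with $n\ge1$ marked points, any homomorphism $\rho$ from the fundamental group of the punctured surface to $\Aut(V)$, and irreducible twisted modules $M^1,\dots,M^n$, we prove that the space of conformal blocks has dimension
$$\sum_{W}\kappa_W(\rho)^{-1}\frac{S_{M^1,W}\cdots S_{M^n,W}}{S_{V,W}^{\,n+2\ell-2}}$$
(Theorem \ref{main}). Here $W$ runs over the irreducible $V$-modules stable under $\rho$, and the scalar $\kappa_W(\rho)$ is read off from the projective action on $W$. The case $\ell=0$, $n=3$ gives the fusion rules for arbitrary $g_1,g_2$ (Corollary \ref{fusion}). For infinite groups we define fusion rules as dimensions of three-point conformal blocks. We do not construct a crossed tensor category over $\Aut(V)$.

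The proof has two steps. For a finite group $G$, sewing gives a lower bound for each space of twisted blocks. These spaces are independent subspaces of a space of blocks for $V^G$, and a count shows that all the bounds are attained. We then show that both sides of the formula are unchanged when $\rho$ is deformed, and that every $\rho$ can be deformed to a homomorphism with finite image. The connection used in this step is modelled on the one over the moduli of principal bundles in \cite{FB}. We rely on three recent preprints: \cite{GJ}, Riesen's theorem that $V^G$ is strongly rational \cite{R}, and Han's theorem that derivations of $V$ are inner \cite{Ha}.

Section 2 describes the twisted modules for an arbitrary automorphism. Section 3 defines conformal blocks and fusion rules. Section 4 constructs the $S$-matrix. Section 5 proves the twisted Verlinde formula, and Section 6 gives applications.

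\section{Basics}

This section reduces twisted modules for arbitrary automorphisms to twisted modules for automorphisms of finite order. Throughout the paper $V$ is \emph{strongly rational}, that is, simple, rational, $C_2$-cofinite, self-dual and of CFT type. Then $L(1)V_1=0$, and $V_1$ is a reductive Lie algebra under $[a,b]=a_0b$ \cite{DM}. We write $a_1b=\langle a,b\rangle\1$ and $V_{\le d}=\bigoplus_{j\le d}V_j$.

\begin{theorem}\label{known}
{\rm (1) (\cite{R}; \cite{CM} for solvable groups.)} For every finite subgroup $G$ of $\Aut(V)$, $V^G$ is strongly rational.

{\rm (2) (\cite{DG,Ha}.)} $\Aut(V)$ is a linear algebraic group acting rationally on each $V_j$, and $a\mapsto a_0$ is an isomorphism of $V_1$ onto its Lie algebra.

{\rm (3) (\cite{BS}.)} A complex linear algebraic group has a finite subgroup that meets every connected component.
\end{theorem}

\begin{lemma}\label{decomp}
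Let $g\in\Aut(V)$.

{\rm (1)} We can write $g=\sigma e^{2\pi ia_0}$ with $\sigma$ of finite order and $a\in V_1^\sigma$.

{\rm (2)} There is an automorphism $\sigma$ of finite order such that every $g'$ near $g$ equals $e^{-b_0}\sigma e^{2\pi ia_0}e^{b_0}$, where $a\in V_1^\sigma$ and $b\in V_1$ depend holomorphically on $g'$.
\end{lemma}

\begin{proof}
(1) The Zariski closure $A$ of $\langle g\rangle$ is commutative, so its identity component consists of exponentials. Hence $g^m=e^{2\pi ima_0}$ for some $m\ge1$ and some $a_0$ in the Lie algebra of $A$. Put $\sigma=ge^{-2\pi ia_0}$. Then $\sigma^m=1$, and $\sigma a=a$ because $\sigma$ commutes with $a_0$.

(2) Write the Jordan decomposition as $g=se^{2\pi iu_0}$, with $s$ semisimple, $u\in V_1^s$ and $u_0$ nilpotent. Consider the map $(b,u')\mapsto e^{-b_0}se^{2\pi iu'_0}e^{b_0}$ on $V_1\times V_1^s$ at the point $(0,u)$. Its differential in $u'$ has image $V_1^s$, since $\ad u$ is nilpotent. Its differential in $b$ has image $(1-g^{-1})V_1\supset(1-s)V_1$. So the map is a submersion at this point and has a local holomorphic section. Write $s=\sigma e^{2\pi ia'_0}$ as in (1). The Zariski closure of $\langle s\rangle$ fixes $V_1^s$ pointwise, so $\sigma u'=u'$ and $[a',u']=0$. Take $a=a'+u'$.
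\end{proof}

We use the twisted modules of \cite{H4,Ba}, with the sign convention of \cite{DLM2,DL}. A \emph{weak $g$-twisted module} is a vector space $M$ with a linear map $v\mapsto Y_M(v,z)$, where each $Y_M(v,z)$ is a finite sum of terms $z^\alpha(\log z)^jA(z)$ with $\alpha\in\C$, $j\ge0$ and $A(z)\in\Hom(M,M((z)))$. We require $Y_M(\1,z)=\mathrm{id}$,
$$Y_M(v,e^{2\pi i}z)=Y_M(gv,z),$$
and, for $u,v\in V$ and large $m$,
\begin{gather}
(z_1-z_2)^m[Y_M(u,z_1),Y_M(v,z_2)]=0,\label{loc}\\
\big((z_1-z_2)^mY_M(u,z_1)Y_M(v,z_2)\big)\big|_{z_1=z_2+z_0}=z_0^mY_M(Y(u,z_0)v,z_2).\label{ass}
\end{gather}
Let $\M(g)$ be the set of isomorphism classes of irreducible weak $g$-twisted modules. If $g$ has finite order, this is the usual notion, $\M(g)$ is finite, and every weak $g$-twisted module is a direct sum of irreducible ordinary ones \cite{DLM1,ADJR,Y}. For $h\in\Aut(V)$, the $h^{-1}gh$-twisted module $M\circ h$ is the space $M$ with vertex operators $Y_M(hv,z)$.

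On a Riemann surface, $\V=\bigcup_d\V^{\le d}$ denotes the sheaf associated with $V$ \cite{FB}. A local coordinate identifies the sections of $\V^{\le d}$ with $V_{\le d}$-valued functions. The transition operators are built from the $L(m)$ with $m\ge0$, so $\Aut(V)$ acts on $\V$. For a holomorphic $V_1$-valued function $\xi(z)$, put
$$\xi_*=\Res_{z_0}Y(\xi(z+z_0),z_0)=\sum_{j\ge0}\frac1{j!}\big(\partial_z^j\xi(z)\big)_j.$$
The operator $\xi_*$ determines $\xi$, and $[\xi_*,\eta_*]=[\xi,\eta]_*$. Since $[L(m),a_j]=-ja_{j+m}$ for $a\in V_1$, $\xi_*$ is an endomorphism of $\V^{\le d}$ that does not depend on the coordinate.

Li's operator \cite{Li} is $\Delta(a,z)=\exp\big((a\log z)_*\big)$. Exponentiating the commutator formula gives, for every $a\in V_1$,
\begin{equation}\label{delta}
\Delta(a,z)Y(u,z_0)=Y(\Delta(a,z+z_0)u,z_0)\Delta(a,z).
\end{equation}
Let $M^{(a)}$ be the space $M$ with vertex operators $Y_M(\Delta(a,z)v,z)$. We also write $o(v)$ for the coefficient of $z^{-\wt v}(\log z)^0$ in the vertex operator of a homogeneous $v$.

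\begin{lemma}\label{growth}
Let $U$ be strongly rational, $N=\bigoplus_\lambda N_\lambda$ an ordinary $U$-module, $v\in U$ and $\epsilon>0$.

{\rm (1)} For $a\in U_1$, the eigenvalues of $a_0$ on $N_\lambda$ are $O(\lambda^{1/2})$ as $\lambda\to\infty$.

{\rm (2)} $\tr_{N_\lambda}o(v)e^{a_0}=O(e^{\epsilon\lambda})$, locally uniformly in $a\in U_1$.

{\rm (3)} For fixed $a$, the traces of $o(v)e^{sa_0}$ on the generalized eigenspaces of $a_0$ in $N_\lambda$ are $O(e^{\epsilon\lambda})$, locally uniformly in $s\in\C$.
\end{lemma}

\begin{proof}
Let $\h$ be a Cartan subalgebra of $U_1$. By \cite{Ma,CKLR}, $U$ is a conformal extension of $V_L\otimes C$, where $L\subset\h$ is a positive definite even lattice of full rank and the commutant $C$ of $\h$ is strongly rational. So $N$ is a finite sum of tensor products of irreducible modules for $V_L$ and $C$. This gives (1), because the semisimple part of $a$ is conjugate to an element of $\h$.

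For $a\in\h$, only the component of $v$ of $\h$-weight zero contributes to (2). It lies in the tensor product of the Heisenberg vertex operator algebra with $C$. Hence $\tr_No(v)e^{a_0}q^{L(0)}$ is a finite sum of products of trace functions of $C$, derivatives of theta functions, quasimodular forms and a power of the Dedekind function. These converge for $0<|q|<1$ \cite{Z}, and Cauchy's estimates give (2) on $\h$. By conjugation, (2) holds locally uniformly on the set of regular semisimple elements. The complement of this set is a hypersurface, so the maximum principle gives (2) on $U_1$.

For (3), assume that the semisimple part of $a$ lies in $\h$. Let $\mathfrak t$ be the real span of the smallest subspace of $\mathbb QL$ whose complex span contains it. Then $\mathfrak t$ commutes with $a$, and the generalized eigenspaces of $a_0$ are the weight spaces of $\mathfrak t$. The traces in (3) are Fourier coefficients of the periodic function $b\mapsto\tr_{N_\lambda}o(v)e^{sa_0+ib_0}$ on $\mathfrak t$, so (2) applies.
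\end{proof}

\begin{proposition}\label{class}
Let $g=\sigma e^{2\pi ia_0}$ as in Lemma \ref{decomp}. Then $M\mapsto M^{(a)}$ is an equivalence from weak $\sigma$-twisted modules to weak $g$-twisted modules. For $M\in\M(\sigma)$, the operator $L(0)$ of $M^{(a)}$ is $L(0)+a_0+\frac12\langle a,a\rangle$, and its generalized eigenspaces are finite dimensional. The contragredient of $M^{(a)}$ is $(M')^{(-a)}$.
\end{proposition}

\begin{proof}
As in \cite{Li,H4}, (\ref{delta}) shows that (\ref{loc}) and (\ref{ass}) pass from $M$ to $M^{(a)}$. The monodromy is multiplied by $e^{2\pi ia_0}$, and twisting by $-a$ is the inverse functor. The formula for $L(0)$ follows from $\Delta(a,z)\omega=\omega+z^{-1}a+\frac12\langle a,a\rangle z^{-2}\1$. Finite dimensionality follows from Lemma \ref{growth}(1) for $U=V^\sigma$. Finally, the operator $e^{zL(1)}(-z^{-2})^{L(0)}$ that defines the contragredient is the transition operator of $\V$ for $z\mapsto1/z$. Since $\xi_*$ is independent of the coordinate, it intertwines $\Delta(-a,z)$ with $\Delta(a,1/z)$.
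\end{proof}

\section{Conformal blocks and fusion rules between twisted modules}

We now define twisted conformal blocks, following \cite{FB} and, for finite groups, \cite{FS}. We then recall what we need about the fixed point subalgebra of a finite group.

Let $X$ be a compact connected Riemann surface of genus $\ell$, with distinct points $p_1,\dots,p_n$ ($n\ge1$) and local coordinates $z_i$ at $p_i$. Put $X^\circ=X\setminus\{p_1,\dots,p_n\}$. A \emph{marking} consists of a base point, arcs $\delta_i$ from it to the $p_i$, and loops $\alpha_j,\beta_j$ ($1\le j\le\ell$) cutting $X$ into a polygon in the usual way, together with a branch of $\log z_i$ along each $\delta_i$. Let $\gamma_i$ be the loop that follows $\delta_i$ and goes counterclockwise around $p_i$. Paths are composed from right to left, and $[x,y]=xyx^{-1}y^{-1}$. The marking is arranged so that the defining relation of $\pi_1(X^\circ)$ is
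$$\gamma_1\cdots\gamma_n[\alpha_1,\beta_1]\cdots[\alpha_\ell,\beta_\ell]=1.$$
Let $\rho:\pi_1(X^\circ)\to\Aut(V)$ be any homomorphism. Put
$$g_i=\rho(\gamma_i),\qquad x_j=\rho(\alpha_j),\qquad y_j=\rho(\beta_j),$$
and let $M^i\in\M(g_i)$.

Consider multivalued holomorphic sections $f$ of $\V^{\le d}\otimes\Omega^1$ on $X^\circ$ whose continuation along each loop $\gamma$ is $\rho(\gamma)^{-1}f$. Write the continuation of $f$ along $\delta_i$ as $f_i(z_i)dz_i$. If $g_i=e^{2\pi iB}$ on $V_{\le d}$, then $z^Bf_i(z)$ is single valued. We call $f$ a \emph{$\rho$-section} if this function is meromorphic at $0$ for each $i$, a condition independent of $B$. Then $Y_{M^i}(f_i(z),z)$ involves only integral powers of $z$, and $f$ acts on $M^1\otimes\dots\otimes M^n$ by
$$\sum_{i=1}^n1\otimes\dots\otimes\Res_zY_{M^i}(f_i(z),z)\otimes\dots\otimes1.$$
A \emph{conformal block} is a linear functional on $M^1\otimes\dots\otimes M^n$ that vanishes on the images of all these operators, for all $d$. The space of blocks is denoted by $\B_\rho(M^1,\dots,M^n)$.

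\begin{lemma}\label{corr}
A functional $\varphi$ is a block if and only if, for every $w=w_1\otimes\dots\otimes w_n$, there is a multivalued holomorphic section $F_\varphi(w)$ of the dual of $\V$ on $X^\circ$ with the following properties.

{\rm (1)} Its continuation along a loop $\gamma$ is $F_\varphi(w)\circ\rho(\gamma)$.

{\rm (2)} Its continuation along $\delta_i$, evaluated on $v\in V$, has the expansion $\varphi(w_1\otimes\dots\otimes Y_{M^i}(v,z_i)w_i\otimes\dots\otimes w_n)$.
\end{lemma}

\begin{proof}
For fixed $d$, the $\rho$-sections are the meromorphic sections, with poles only at the $p_i$, of a vector bundle $\mathcal E$ on $X$. The series in (2) define formal Laurent sections of $\mathcal E^*\otimes\Omega^1$ at the $p_i$. By Serre duality in the form of the strong residue theorem \cite{FB}, they come from a global section if and only if their residue pairing with every $\rho$-section vanishes.
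\end{proof}

Take $X=\mathbb P^1$ and $(p_1,p_2,p_3)=(1,0,\infty)$, with coordinates $z-1,z,1/z$, arcs in the upper half-plane and principal branches. For $M^i\in\M(g_i)$ with $g_3=g_1g_2$, we define the \emph{fusion rule}
$$N_{M^1,M^2}^{M^3}=\dim\B_\rho(M^1,M^2,(M^3)').$$
By Lemma \ref{corr}, it is the dimension of the space of linear maps $I$ from $M^1\otimes M^2$ to the completion of $M^3$ such that
\begin{equation}\label{three}
\begin{gathered}
\langle w',Y_{M^3}(v,z)I(w_1\otimes w_2)\rangle,\qquad\langle w',I(Y_{M^1}(v,z-1)w_1\otimes w_2)\rangle,\\
\langle w',I(w_1\otimes Y_{M^2}(v,z)w_2)\rangle
\end{gathered}
\end{equation}
are expansions of one multivalued function on $\C\setminus\{0,1\}$, with the same branch on the upper half-plane. This is the usual duality property of an intertwining map. For finite groups, Proposition \ref{finite} will show that it gives the fusion rules of \cite{DL,GJ}.

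For a strongly rational $U$, we write $\B_U$ for spaces of untwisted blocks. For a module $N$, let $c_{N,\lambda}\in N_\lambda\otimes N_\lambda^*$ be the canonical element. The following results are taken from \cite{Gu}; part (3) uses \cite{DGT}.

\begin{theorem}\label{sew}
{\rm (1)} Consider a holomorphic family of functionals over a family of pointed surfaces with connected base. If it consists of $U$-blocks on a nonempty open set, then it consists of $U$-blocks everywhere.

{\rm (2)} Let $\tilde X$ be a possibly disconnected pointed surface with two further points, labelled by $N$ and $N'$. Assume that every component contains one of the other marked points. Let the coordinates $\zeta,\zeta'$ at the two points identify disjoint neighborhoods, free of other marked points, with discs of radii $r,r'$, where $rr'>1$. Let $X$ be obtained by removing $|\zeta|\le1/r'$ and $|\zeta'|\le1/r$ and gluing by $\zeta\zeta'=1$. For a $U$-block $\varphi$ on $\tilde X$, the series
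$$\Sew\,\varphi(w)=\sum_\lambda\varphi(w\otimes c_{N,\lambda})$$
converges absolutely to a $U$-block on $X$. The convergence is locally uniform in holomorphic families.

{\rm (3)} The sum of these maps over the irreducible $N$ is an isomorphism onto the space of $U$-blocks on $X$.
\end{theorem}

In particular, if $\Lambda=\bigoplus_NN\boxtimes_UN'$, summed over the irreducible $U$-modules, then
\begin{equation}\label{untwisted}
\dim\B_U(N^1,\dots,N^n)=\dim\Hom_U(N^1\boxtimes_U\dots\boxtimes_UN^n\boxtimes_U\Lambda^{\boxtimes\ell},U).
\end{equation}

Now let $G\subset\Aut(V)$ be finite and $U=V^G$. The $V$-modules in the modular tensor category \cite{H2} of $U$-modules form a $G$-graded fusion category $\Rep(V)$. Its simple objects are the elements of $\bigcup_{g\in G}\M(g)$, and duals are contragredients. Induction $\F$ from $U$-modules is a tensor functor, left adjoint to restriction \cite{KO,CKM,Mc,GJ}. As in \cite{GJ}, the tensor product $\boxtimes$ over $V$ is formed with the right action obtained from the braiding, namely $e^{zL(-1)}Y_M(v,e^{\pi i}z)w$. We write $[A:M]$ for multiplicities in $\Rep(V)$. The decomposition of twisted modules under $U$ \cite{DRX} gives, for simple $M$ and $N$,
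\begin{equation}\label{homU}
\dim\Hom_U(M,N)=|\{h\in G\mid M\circ h\cong N\}|.
\end{equation}

\begin{lemma}\label{base}
If $\rho$ takes values in $G$, $\ell=0$ and $n\le3$, then $\dim\B_\rho(M^1,\dots,M^n)\ge[M^1\boxtimes\dots\boxtimes M^n:V]$.
\end{lemma}

\begin{proof}
A change of $z_i$ or of the branch of $\log z_i$ is implemented by an invertible operator on $M^i$ \cite{FS}. The pure mapping class group of a sphere with at most three punctures is trivial. So we may use the standard points, coordinates and arcs. For $n=1$, pairing with $\1$ is a block on $V'\cong V$. For $n=2$, the pairing of $M$ with $M'$ is a block.

For $n=3$, a morphism $M^1\boxtimes M^2\to M^3$ is an intertwining operator $\Y$ of $U$-modules that is left $V$-linear and $V$-balanced \cite{CKM}. Put $I(w_1\otimes w_2)=\Y(w_1,1)w_2$. The series (\ref{three}) are products and iterates of intertwining operators of $U$, so they converge and extend to multivalued functions on $\C\setminus\{0,1\}$ \cite{H3}. Left linearity says that the first two agree for real $z$ slightly larger than $1$. Balancing says that the last two agree for real $z$ slightly smaller than $1$, with $\arg(z-1)=\pi$. So $I$ is a block for $M^1,M^2,(M^3)'$, and it determines $\Y$.
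\end{proof}

\section{Modular invariance for arbitrary automorphisms}

The aim of this section is to attach an $S$-matrix to every automorphism. We use Zhu's operators $Y[v,z]=Y(e^{zL(0)}v,e^z-1)=\sum_mv[m]z^{-m-1}$ and $L[0]$ \cite{Z,DLM2}. Let $q=e^{2\pi i\tau}$, and let $c$ be the central charge. For $M\in\M(g)$, put
$$Z_M(v,\tau)=\tr_Mo(v)q^{L(0)-c/24},$$
summed over the generalized eigenspaces of $L(0)$.

A \emph{lift} of $g$ to $W\in\M(1)$ is an operator $\phi$ on $W$ with $\phi Y_W(v,z)=Y_W(gv,z)\phi$. Let $\M(1,g)$ be the set of $W$ with $W\circ g\cong W$. For such $W$ the lifts are the multiples of one invertible operator, and for other $W$ the only lift is zero. The operator $e^{a_0}$ on $W$ lifts $e^{a_0}\in\Aut(V)$.

We fix invertible lifts $\phi_W(g)$ with $\phi_W(g^{-1})=\phi_W(g)^{-1}$ as follows. If $g$ has finite order $T$, we require $\phi_W(g)^T=1$. If $g$ has infinite order, we choose one decomposition $g=\sigma e^{2\pi ia_0}$ for each pair $\{g,g^{-1}\}$ and put $\phi_W(g)=\phi_W(\sigma)e^{2\pi ia_0}$.

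For $M\in\M(g)$ we look for lifts $\bS_W(M)$ of $g^{-1}$ such that, for all $v\in V$,
\begin{equation}\label{S}
Z_M(v,-1/\tau)=\sum_{W\in\M(1)}\tr_Wo(\tau^{L[0]}v)\,\bS_W(M)\,q^{L(0)-c/24}.
\end{equation}
Such lifts are unique. Indeed, the operators $o(v)$ exhaust the direct sum of the endomorphism algebras of the top levels of the $W$, so the lowest power of $q$ in a nontrivial relation gives a contradiction. We define $S_{M,W}$ for $W\in\M(1,g)$ by
$$\bS_W(M)=S_{M,W}\,\phi_W(g)^{-1}.$$

For $g$ of finite order, (\ref{S}) holds by \cite{DLM2}, and $(S_{M,W})$ is the $S$-matrix of orbifold theory. Both sides then vanish on the eigenspaces of $g$ other than $V^g$. We will use the following form of the results of Gu and Jiang \cite[Theorems 1.3 and 1.4]{GJ}. Their entry $S_{M,W}$ is our $S_{M',W}$, and their fusion action of $M$ on $W$ is $\bS_W(M')/S_{V,W}$.

\begin{theorem}\label{GJ}
If $g$ has finite order, then $(S_{M,W})_{M\in\M(g),W\in\M(1,g)}$ is a unitary square matrix. If $G$ is finite and $\bS_W$ is extended additively to $\Rep(V)$, then
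$$\bS_W(M\boxtimes N)=\bS_W(N)\bS_W(M)/S_{V,W}.$$
\end{theorem}

The square of the untwisted $S$-matrix is the permutation $W\mapsto W'$, and the matrix is symmetric \cite{H1}. Hence every untwisted object $A$ of $\Rep(V)$ satisfies
\begin{equation}\label{mult}
[A:V]=\sum_{W\in\M(1)}S_{V,W}\,\bS_W(A).
\end{equation}

\begin{theorem}\label{modular}
Let $g\in\Aut(V)$ be arbitrary. For $M\in\M(g)$, the series $Z_M(v,\tau)$ converges absolutely and satisfies {\rm(\ref{S})}. The matrix $(S_{M,W})_{M\in\M(g),W\in\M(1,g)}$ is square and unitary, and $S_{M',W}=\overline{S_{M,W}}$. Moreover,
\begin{align}
\bS_{W\circ h}(M\circ h)&=\bS_W(M)&&(h\in\Aut(V)),\label{equiv}\\
\bS_W(N^{(a)})&=\bS_W(N)e^{-2\pi ia_0}&&(N\in\M(\sigma),\ a\in V_1^\sigma),\label{inner}
\end{align}
where $\sigma$ is any automorphism of finite order.
\end{theorem}

\begin{proof}
Write $M=N^{(a)}$ with $N\in\M(\sigma)$, and put $U=V^\sigma$. We have $\Delta(a,1)=e^{a[1]}$. A generalized eigenvector $v$ of $a_0$ with nonzero eigenvalue contributes nothing to the traces, since its modes shift the eigenvalues of $a_0$. So Proposition \ref{class} gives
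\begin{equation}\label{Za}
Z_{N^{(a)}}(v,\tau)=\tr_No(e^{a[1]}v)\,q^{L(0)+a_0+\frac12\langle a,a\rangle-c/24}.
\end{equation}
By Lemma \ref{growth}, this converges absolutely, and it is entire in $t$ when $a$ is replaced by $ta$. The same is true of $\tr_Wo(v)\bS_W(N)e^{-2\pi ita_0}q^{L(0)-c/24}$ for $v\in U$. Both expressions vanish on the other eigenspaces of $\sigma$. It is therefore enough to prove (\ref{S}), with the lifts (\ref{inner}), for $v\in U$ and as an identity of power series in $t$.

The calculation follows the idea of \cite{Mi}. Let $E_{2k}$ be the Eisenstein series normalized as in \cite{DLM2}, and put
$$P_\tau=a[-1]-\sum_{k\ge1}E_{2k}(\tau)a[2k-1].$$
Zhu's recursion formula \cite{Z} gives, on any $U$-module,
\begin{equation}\label{zhu}
\tr o(v)a_0^{j+1}q^{L(0)}=\tr o(P_\tau v)a_0^jq^{L(0)}.
\end{equation}
The factor $a_0^j$ does not affect its proof, because it commutes with all modes of $a$. Since $[a[1],P_\tau]=\langle a,a\rangle$, formulas (\ref{Za}) and (\ref{zhu}) give
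$$Z_{N^{(ta)}}(v,\tau)=Z_N(e^{tQ_\tau}v,\tau),\qquad Q_\tau=2\pi i\tau P_\tau+a[1].$$
Now $E_2(-1/\tau)=\tau^2E_2(\tau)-\tau/2\pi i$, and $E_{2k}$ is modular for $k\ge2$. Hence
$$\tau^{L[0]}P_{-1/\tau}\tau^{-L[0]}=\tau P_\tau+\frac{a[1]}{2\pi i},\qquad\tau^{L[0]}Q_{-1/\tau}\tau^{-L[0]}=-2\pi iP_\tau.$$
Apply (\ref{S}) for $N$, and then (\ref{zhu}) on the eigenspaces of $\phi_W(\sigma)$. We obtain
\begin{align*}
Z_{N^{(ta)}}(v,-1/\tau)&=\sum_W\tr_Wo(e^{-2\pi itP_\tau}\tau^{L[0]}v)\bS_W(N)q^{L(0)-c/24}\\
&=\sum_W\tr_Wo(\tau^{L[0]}v)\bS_W(N)e^{-2\pi ita_0}q^{L(0)-c/24}.
\end{align*}
This proves (\ref{S}) and (\ref{inner}). Formula (\ref{equiv}) follows from $Z_{M\circ h}(v,\tau)=Z_M(hv,\tau)$ and uniqueness.

Suppose that $g$ has finite order. Applying (\ref{mult}) and Theorem \ref{GJ} to $N\boxtimes M'$, with $M,N\in\M(g)$, gives $\sum_WS_{M',W}S_{N,W}=\delta_{M,N}$. By unitarity, $S_{M',W}=\overline{S_{M,W}}$. For $g$ of infinite order, use the decomposition that defines $\phi_W(g)$. Then $\M(1,g)=\M(1,\sigma)$, and (\ref{inner}) and Proposition \ref{class} give $S_{N^{(a)},W}=S_{N,W}$ and $S_{(N^{(a)})',W}=S_{N',W}$. So the remaining assertions follow from those for $\sigma$.
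\end{proof}

If $\phi$ is an invertible lift of $h$ to $W$, then $\phi$ is an isomorphism $W\to W\circ h$, and (\ref{equiv}) becomes
\begin{equation}\label{conj}
\bS_W(M\circ h)=\phi^{-1}\bS_W(M)\phi.
\end{equation}

\section{Twisted Verlinde formula}

We keep the notation of Section 3. Let $\M(1,\rho)$ be the set of $W\in\M(1)$ that are stable under the image of $\rho$. For such $W$, the operator
$$\kappa_W(\rho)=\phi_W(g_1)\cdots\phi_W(g_n)\,[\phi_W(x_1),\phi_W(y_1)]\cdots[\phi_W(x_\ell),\phi_W(y_\ell)]$$
lifts the identity, so it is a nonzero scalar. The main result of the paper is the following.

\begin{theorem}\label{main}
Let $V$ be a strongly rational vertex operator algebra and $X$ a marked compact Riemann surface of genus $\ell\ge0$ with $n\ge1$ marked points. For every homomorphism $\rho:\pi_1(X^\circ)\to\Aut(V)$ and all $M^i\in\M(\rho(\gamma_i))$,
\begin{equation}\label{verlinde}
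\dim\B_\rho(M^1,\dots,M^n)=\sum_{W\in\M(1,\rho)}\kappa_W(\rho)^{-1}\frac{S_{M^1,W}\cdots S_{M^n,W}}{S_{V,W}^{\,n+2\ell-2}}.
\end{equation}
\end{theorem}

\begin{corollary}\label{fusion}
Let $g_1,g_2$ be any automorphisms of $V$, and let $g_3=g_1g_2$. Define $\kappa_W(g_1,g_2)$ by $\phi_W(g_1)\phi_W(g_2)=\kappa_W(g_1,g_2)\phi_W(g_3)$. Then, for $M^i\in\M(g_i)$,
$$N_{M^1,M^2}^{M^3}=\sum_{W\in\M(1,g_1)\cap\M(1,g_2)}\kappa_W(g_1,g_2)^{-1}\frac{S_{M^1,W}S_{M^2,W}\overline{S_{M^3,W}}}{S_{V,W}}.$$
These numbers are the structure constants of an associative ring with basis $\bigcup_{g\in\Aut(V)}\M(g)$.
\end{corollary}

When $g_1,g_2$ generate a finite group, the formula is that of \cite{GJ}. For a group of prime order, $\phi_W$ can be chosen to be a representation, and we recover the main theorem of \cite{DL}.

The $W$-term of (\ref{verlinde}) can be written as the scalar operator
\begin{equation}\label{term}
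S_{V,W}^{\,2-n-2\ell}\,[\phi_W(x_\ell),\phi_W(y_\ell)]^{-1}\cdots[\phi_W(x_1),\phi_W(y_1)]^{-1}\,\bS_W(M^n)\cdots\bS_W(M^1),
\end{equation}
which does not depend on the choice of lifts. We prove Theorem \ref{main} for finite groups in the first two subsections and study deformations in the third. The proof is completed in the last subsection.

\subsection{A lower bound for finite groups}
In this subsection and the next, $\rho$ takes values in a finite group $G$, and $U=V^G$. Every twisted block is then a $U$-block. For $x,y\in G$, put
$$H(x,y)=\bigoplus_{M\in\M(x)}M\boxtimes(M'\circ y^{-1}),$$
and define
$$m_\rho(M^1,\dots,M^n)=[M^1\boxtimes\dots\boxtimes M^n\boxtimes H(x_1,y_1)\boxtimes\dots\boxtimes H(x_\ell,y_\ell):V].$$

\begin{proposition}\label{lower}
$\dim\B_\rho(M^1,\dots,M^n)\ge m_\rho(M^1,\dots,M^n)$.
\end{proposition}

\begin{proof}
We argue by induction on $3\ell+n$, for all marked surfaces at once. Lemma \ref{base} covers $\ell=0$, $n\le3$. In the other cases we cut $X$ along an analytic simple closed curve and fill in two discs.

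If $\ell\ge1$, cut along a curve parallel to $\alpha_1$. The resulting surface has genus $\ell-1$ and two new points. The two pieces of $\beta_1$ give the arcs to these points, and the new loops are $\alpha_1$ and $\beta_1\alpha_1^{-1}\beta_1^{-1}$. Put $y=y_1$. For $M\in\M(x_1)$, label the new points by $M$ and $M'\circ y^{-1}$.

If $\ell=0$ and $n\ge4$, cut along a curve in the class of $\gamma_1\gamma_2$, and put $y=1$. For $M\in\M(g_1g_2)$, label the two resulting spheres by $(M^1,M^2,M')$ and $(M,M^3,\dots,M^n)$.

Let $\tilde\B_M$ be the space of twisted blocks on the cut surface $\tilde X$; in the second case it is a tensor product of two such spaces. By induction, $\sum_M\dim\tilde\B_M\ge m_\rho(M^1,\dots,M^n)$. An annular neighborhood of the curve exhibits $X$ as a sewing of $\tilde X$ as in Theorem \ref{sew}. We take $r=r'>1$, the coordinate $\zeta$ at the point labelled $M$, and $\log\zeta'=-\log\zeta$. It suffices to show that $\Sew$ embeds $\bigoplus_M\tilde\B_M$ in $\B_\rho(M^1,\dots,M^n)$.

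\emph{Sewing produces twisted blocks.} Let $\varphi\in\tilde\B_M$, and let $p$ be a point of the universal cover of a component of $\tilde X^\circ$, with a local coordinate. Evaluating $F_\varphi$ at $p$ gives a functional with one more argument $v\in V$. We claim that it is a $U$-block, with the $U$-module $V$ at $p$. For $p$ near one of the $p_i$, it is obtained by sewing $\varphi$ with the three-point $U$-block $Y_{M^i}$. So the claim holds there by Theorem \ref{sew}(2), and everywhere by Theorem \ref{sew}(1).

Apply Theorem \ref{sew}(2) to these blocks, shrinking a disc if it contains $p$. It follows that
$$F=\sum_\lambda F_\varphi(w\otimes c_{M,\lambda})$$
converges locally uniformly outside $|\zeta|\le1/r$ and $|\zeta'|\le1/r$. Its Laurent coefficients, in fractional powers of the coordinates, can therefore be computed term by term. At $p_i$, this gives the expansion required of $\Sew\,\varphi$ in Lemma \ref{corr}(2). On the annulus, use the identity
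$$(v_m\otimes1)c_{M,\lambda}=(1\otimes v_m^{\,t})c_{M,\lambda+\wt v-m-1}.$$
By the definition of $M'$, it shows that the branch of $F$ reached along the arc to $\zeta=0$ agrees with the branch of $F\circ y$ reached along the arc to $\zeta'=0$. Hence $F$ continues over $X^\circ$ with monodromy $\rho$, and $\Sew\,\varphi$ is a twisted block.

\emph{Sewing is injective.} Suppose that $\sum_M\Sew\,\varphi_M=0$. Decompose each $M$ into irreducible $U$-modules. For an irreducible $U$-module $N$, let $\psi_N$ be the sum of the restrictions of the $\varphi_M$ to $N\otimes N'$, with one term for each copy of $N$ in each $M$. By Theorem \ref{sew}(3), every $\psi_N$ is zero. So for every $\lambda$, the element $(c_{M,\lambda})_M$ belongs to
$$K=\Big\{(u_M)\in\bigoplus_MM\otimes M'\ \Big|\ \sum_M\varphi_M(w\otimes u_M)=0\text{ for all }w\Big\}.$$
If $(u_M)\in K$, then $\sum_MF_{\varphi_M}(w\otimes u_M)$ has zero expansion at each $p_i$, so it vanishes on every component of $\tilde X$. Its expansions at the two new points show that $K$ is stable under the modes of $V$ on either factor. The spaces $M\otimes M'$ are pairwise inequivalent irreducible modules for these operators. Thus $K$ is the whole direct sum, and every $\varphi_M$ is zero.
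\end{proof}

\subsection{The formula for finite groups}
The reverse inequality rests on an analogue of Dedekind's independence of field automorphisms.

\begin{lemma}\label{dedekind}
Let $M\in\M(g)$ with $g\in G$, and let $\psi_h$ $(h\in G)$ be linear functionals on $M$. If $\sum_h\psi_h(Y_M(hv,z)w)=0$ for all $v\in V$ and $w\in M$, then every $\psi_h$ is zero.
\end{lemma}

\begin{proof}
Let $K\subset\bigoplus_{h\in G}M$ be the graded subspace spanned by the coefficients of the series $(Y_M(hv,z)w)_h$. We must show that $K$ is the whole space. Let $(\chi_h)$ be an element of the graded dual that annihilates $K$. By (\ref{loc}), for large $m$,
$$(z_1-z_2)^m\sum_h\chi_h\big(Y_M(u,z_1)Y_M(hv,z_2)w\big)=0.$$
Also, $(z_1-z_2)^m\sum_h\chi_h(Y_M(hu,z_1)Y_M(hv,z_2)w)$ is a Laurent polynomial in fractional powers of $z_1,z_2$. By (\ref{ass}), it vanishes after the substitution $z_1=z_2+z_0$, so it is zero. In both identities we may cancel $(z_1-z_2)^m$, since the powers of $z_2$ are bounded below.

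Hence $K$ is stable under the coefficients of both $\bigoplus_hY_M(u,z)$ and $\bigoplus_hY_M(hu,z)$. The summands are irreducible for these operators. An equivalence between the summands $h$ and $h'$ is a scalar by Schur's lemma, which forces $Y_M(hu,z)=Y_M(h'u,z)$ and so $h=h'$. Taking $v=\1$ shows that $K$ projects onto every summand. Therefore $K$ is the whole space.
\end{proof}

\begin{proposition}\label{finite}
If $\rho$ has finite image, then $\dim\B_\rho(M^1,\dots,M^n)=m_\rho(M^1,\dots,M^n)$, and {\rm(\ref{verlinde})} holds.
\end{proposition}

\begin{proof}
Fix $M^1,\dots,M^n$. Consider all tuples $s=(\rho_s,h_{s,2},\dots,h_{s,n})$, where $h_{s,i}\in G$ and $\rho_s:\pi_1(X^\circ)\to G$ satisfies $\rho_s(\gamma_i)=h_{s,i}^{-1}g_ih_{s,i}$ for all $i$, with $h_{s,1}=1$. Each tuple gives a subspace
$$\B_s=\B_{\rho_s}(M^1,M^2\circ h_{s,2},\dots,M^n\circ h_{s,n})\subset\B_U(M^1,\dots,M^n).$$
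Let $m_s$ be the lower bound for $\dim\B_s$ given by Proposition \ref{lower}.

We first show that the sum of the $\B_s$ is direct. Take a shortest relation $\sum_s\varphi_s=0$ with $0\ne\varphi_s\in\B_s$. Then $\sum_sF_{\varphi_s}(w)$ has zero expansion at $p_1$, so it vanishes identically. Continuing it along a loop $\gamma$ and then along $\delta_i$ gives
$$\sum_s\varphi_s\big(w_1\otimes\dots\otimes Y_{M^i}(h_{s,i}\rho_s(\gamma)v,z)w_i\otimes\dots\otimes w_n\big)=0.$$
The tuples are distinct, so we can choose $i$ and $\gamma$ for which the elements $h_{s,i}\rho_s(\gamma)$ are not all equal. Lemma \ref{dedekind} then gives a shorter relation, a contradiction.

Next we show that $\sum_sm_s=\dim\B_U(M^1,\dots,M^n)$. By adjunction and (\ref{homU}), $\F(M)\cong\bigoplus_{h\in G}M\circ h$ for simple $M$, and
$$\F(\Lambda)\cong\bigoplus_{M,N}\Hom_U(M,N)\otimes(M\boxtimes N')\cong\bigoplus_{x,y\in G}H(x,y),$$
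where $M,N$ run over the simple objects of $\Rep(V)$. By duality and adjunction, (\ref{untwisted}) gives
$$\dim\B_U(M^1,\dots,M^n)=[M^1\boxtimes\F(M^2)\boxtimes\dots\boxtimes\F(M^n)\boxtimes\F(\Lambda)^{\boxtimes\ell}:V].$$
Expand the right side. The terms whose group elements violate the relation of $\pi_1(X^\circ)$ vanish by the $G$-grading, and the other terms are the $m_s$. Thus
$$\sum_sm_s\le\sum_s\dim\B_s\le\dim\B_U(M^1,\dots,M^n)=\sum_sm_s,$$
and $\dim\B_s=m_s$ for every $s$.

It remains to evaluate $m_\rho$. By Theorem \ref{GJ} and (\ref{equiv}),
$$S_{V,W}\,\bS_W(H(x,y))=\sum_{M\in\M(x)}\bS_{W\circ y}(M')\,\bS_W(M).$$
By Theorem \ref{modular}, $\sum_MS_{M',W_1}S_{M,W}=\delta_{W_1,W}$ for $W_1,W\in\M(1,x)$. So the right side is zero unless $W$ is stable under both $x$ and $y$. In that case it equals
$$\phi_W(y)\phi_W(x)\phi_W(y)^{-1}\phi_W(x)^{-1}=[\phi_W(x),\phi_W(y)]^{-1}.$$
Now (\ref{mult}) and Theorem \ref{GJ} express $m_\rho$ as the sum of the terms (\ref{term}) over $W\in\M(1,\rho)$.
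\end{proof}

\subsection{Deformation of the monodromy}
Let $\D$ be a closed disc with coordinate $t$. All functions and sheaves on $\D$ are understood to be defined near $\D$. The ring $R$ of holomorphic functions on $\D$ is a principal ideal domain. Let $\rho_t$ be a holomorphic family of homomorphisms such that
\begin{equation}\label{family}
\rho_t(\gamma_i)=k_i^{-1}\sigma_ie^{2\pi ia^i_0}k_i,\qquad k_i=e^{b^i_0}.
\end{equation}
Here $\sigma_i$ has finite order and is independent of $t$, while $a^i\in V_1^{\sigma_i}$ and $b^i\in V_1$ are holomorphic in $t$. Fix $N^i\in\M(\sigma_i)$ and put $M^i_t=(N^i)^{(a^i)}\circ k_i$. By Proposition \ref{class}, for each $t$ the map $N^i\mapsto M^i_t$ is a bijection from $\M(\sigma_i)$ onto $\M(\rho_t(\gamma_i))$.

\begin{proposition}\label{left}
The dimension of $\B_{\rho_t}(M^1_t,\dots,M^n_t)$ is finite and independent of $t$.
\end{proposition}

\begin{proof}
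Put $\Delta_i=\Delta(a^i,z)k_i$, so that $Y_{M^i_t}(v,z)=Y_{N^i}(\Delta_iv,z)$. Continuation around $z=0$ changes $\Delta_i$ into $\sigma_i^{-1}\Delta_i\rho_t(\gamma_i)$. Hence, for a $\rho_t$-section $f$, the function $\hat f_i=\Delta_if_i$ has the form
\begin{equation}\label{series}
\sum_mv^{(m)}z^m,\qquad\sigma_iv^{(m)}=e^{-2\pi im}v^{(m)},
\end{equation}
with exponents $m$ rational and bounded below. It acts on $N^i$ by $\sum_m(v^{(m)})_m$.

The sections of $\V^{\le d}\otimes\Omega^1$ with monodromy as in Section 3 form a holomorphic vector bundle on $X^\circ\times\D$. Extend it to a bundle $\mathcal E_d$ on $X\times\D$ by declaring $f$ regular at $p_i$ when $\hat f_i$ has no negative exponents. Let $D=\sum_ip_i$. For any vector bundle $\mathcal E$ on $X\times\D$,
\begin{equation}\label{vanish}
H^1(X\times\D,\mathcal E(\nu D))=0\quad\text{for large }\nu.
\end{equation}
Indeed, $H^1$ vanishes on all fibers for large $\nu$ by semicontinuity and compactness, and then Grauert's theorem and Cartan's Theorem B apply.

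Let $\mathcal L$ be the union over $d$ and $\nu$ of the spaces of global sections of $\mathcal E_d(\nu D)$. It acts $R$-linearly on $\mathbb N=N^1\otimes\dots\otimes N^n\otimes R$. Put $Q=\mathbb N/\mathcal L\mathbb N$. By (\ref{vanish}), every section on a fiber extends to an element of $\mathcal L$. So the dual of the fiber of $Q$ at $t$ is $\B_{\rho_t}(M^1_t,\dots,M^n_t)$. A finitely generated $R$-module with a connection has no torsion, and hence is free. We show that $Q$ is such a module.

\emph{Finite generation.} The algebra $V^{\sigma_i}$ is $C_2$-cofinite, and $N^i$ is a finitely generated module for it. By Buhl's spanning set \cite{Bu}, there is a $d$ with the following property. For every $i$ and every $m_0$, the vectors $v_{-m}w$ with $v\in V^{\sigma_i}_{\le d}$, $m>m_0$ and $w\in N^i$ span a subspace of finite codimension in $N^i$. Choose $\nu$ as in (\ref{vanish}) for $\mathcal E_d$, and take $m_0=d+\nu$.

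For homogeneous $v\in V^{\sigma_i}_{\le d}$ and $m>m_0$, (\ref{vanish}) gives $f\in\mathcal L$ with values in $V_{\le d}$ such that $\hat f_j=\delta_{ij}vz^{-m}+O(z^{-\nu})$ for all $j$. It acts as $v_{-m}$ on the $i$-th factor, plus operators that raise the total weight by at most $d+\nu-1$. The operator $v_{-m}$ raises the weight by more than this. So every homogeneous vector of sufficiently large weight is congruent modulo $\mathcal L\mathbb N$ to an $R$-linear combination of vectors of smaller weight. Hence $Q$ is finitely generated.

\emph{The connection.} By Theorem \ref{known}(2), we can define $\theta_\gamma(t)\in V_1$ by $\rho_t(\gamma)^{-1}\partial_t\rho_t(\gamma)=(\theta_\gamma)_0$. Then $\theta_{\gamma\gamma'}=\rho_t(\gamma')^{-1}\theta_\gamma+\theta_{\gamma'}$. Write $T_\gamma$ for continuation along $\gamma$, and consider multivalued $V_1$-valued functions $\xi$ with
\begin{equation}\label{affine}
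T_\gamma\xi=\rho_t(\gamma)^{-1}\xi+\theta_\gamma.
\end{equation}
By the cocycle identity, the local solutions form a torsor over $X^\circ\times\D$ under the bundle $\mathcal G$ of solutions of $T_\gamma\eta=\rho_t(\gamma)^{-1}\eta$.

Since $\xi\mapsto\xi_*$ preserves brackets, the formula for the derivative of an exponential gives $\Delta_i^{-1}\partial_t\Delta_i=(\lambda_i)_*$ for a multivalued $V_1$-valued function $\lambda_i$ near $p_i$. Differentiating $T_{\gamma_i}\Delta_i=\sigma_i^{-1}\Delta_i\rho_t(\gamma_i)$ shows that $\lambda_i$ satisfies (\ref{affine}) for $\gamma=\gamma_i$. Extend $\mathcal G$ over $p_i$ by declaring $\eta$ regular when $z^{a^i_0}k_i\eta$ has no negative exponents. Extend the torsor by declaring $\lambda_i$ regular. By (\ref{vanish}) for $\mathcal G$, there is a global solution $\xi$ of (\ref{affine}) such that each
$$\hat\eta_i=z^{a^i_0}k_i(\xi-\lambda_i)$$
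has the form (\ref{series}), with coefficients in $V_1\otimes R$.

For $f\in\mathcal L$, put $\nabla f=\partial_tf+\xi_*f$. We have
$$T_\gamma\partial_tf=\rho_t(\gamma)^{-1}\partial_tf-(\theta_\gamma)_0\rho_t(\gamma)^{-1}f,$$
so (\ref{affine}) gives $T_\gamma\nabla f=\rho_t(\gamma)^{-1}\nabla f$. Near $p_i$ we have $\Delta_i(\xi-\lambda_i)_*\Delta_i^{-1}=(\hat\eta_i)_*$, and therefore
\begin{equation}\label{local}
\Delta_i(\nabla f)_i=\partial_t\hat f_i+(\hat\eta_i)_*\hat f_i.
\end{equation}
Hence $\nabla f\in\mathcal L$. On $\mathbb N$, define
$$\nabla=\partial_t+\sum_i\Res_zY_{N^i}(\hat\eta_i(z),z).$$
The commutator formula for the $\sigma_i$-twisted module $N^i$ says that
$$[\Res_zY_{N^i}(\hat\eta_i,z),\Res_zY_{N^i}(\hat f_i,z)]=\Res_zY_{N^i}((\hat\eta_i)_*\hat f_i,z).$$
With (\ref{local}), this shows that the commutator of $\nabla$ with the action of $f$ is the action of $\nabla f$. So $\nabla$ preserves $\mathcal L\mathbb N$ and induces a connection on $Q$.
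\end{proof}

\begin{proposition}\label{right}
The right side of {\rm(\ref{verlinde})} for $\rho_t$ and $M^1_t,\dots,M^n_t$ is independent of $t$.
\end{proposition}

\begin{proof}
The identity component of $\Aut(V)$ is generated by the $e^{a_0}$, so it stabilizes every $W$. Hence $\M(1,\rho_t)$ does not depend on $t$. Fix $W$ in this set. Call a holomorphic family $u(t)$ of invertible lifts to $W$ \emph{horizontal} if $u^{-1}\partial_tu=b(t)_0$ for some $b(t)\in V_1$. Constant families and the families $e^{b(t)_0}$ are horizontal. So are products and inverses of horizontal families, because a lift of $h$ conjugates $b_0$ to $(hb)_0$. A horizontal family of scalars is constant. Indeed, if $b_0$ is a scalar on $W$, then $Y_W(b_0v,z)=0$ for all $v$, so $b_0=0$ on $V$ and $b=0$.

By (\ref{inner}) and (\ref{conj}),
$$\bS_W(M^i_t)=e^{-b^i_0}\,\bS_W(N^i)\,e^{-2\pi ia^i_0}e^{b^i_0}.$$
This family is either zero or horizontal. Near any $t_0$, we can write $\rho_t(\alpha_j)=\rho_{t_0}(\alpha_j)e^{b(t)_0}$, which gives a horizontal lift, and likewise for $\beta_j$. So the scalar (\ref{term}) is either zero or horizontal, and hence constant.
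\end{proof}

\subsection{Proof of Theorem \ref{main}}
Since $n\ge1$, the group $\pi_1(X^\circ)$ is free, and the homomorphisms $\rho$ form the complex manifold $\Aut(V)^{2\ell+n-1}$. Call $\rho$ \emph{good} if (\ref{verlinde}) holds for all choices of the $M^i$.

By Lemma \ref{decomp}(2), every $\rho_0$ is the center of a coordinate ball in which each point is joined to $\rho_0$ by a family of the form (\ref{family}). By Propositions \ref{left} and \ref{right}, either all points of this ball are good or none is. So the good homomorphisms form a union of connected components. By Theorem \ref{known}(3), every component contains a homomorphism with finite image, and this is good by Proposition \ref{finite}. \qed

\begin{proof}[Proof of Corollary \ref{fusion}]
The formula is the case $\ell=0$, $n=3$ of Theorem \ref{main}, since $S_{M',W}=\overline{S_{M,W}}$. By unitarity, it gives
$$\sum_{M^3}N_{M^1,M^2}^{M^3}\bS_W(M^3)=\bS_W(M^2)\bS_W(M^1)/S_{V,W}$$
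for all $W$. An element of the span of $\M(g)$ is determined by its images under the $\bS_W$, so associativity follows.
\end{proof}

\section{Applications to affine and holomorphic vertex operator algebras}

We finish with some cases in which the formula can be made explicit. Let $\tilde K$ be the simply connected complex Lie group with Lie algebra $V_1$. It acts on $V$ and on every irreducible $V$-module.

\begin{corollary}\label{reduce}
Let $G\subset\Aut(V)$ be finite, $\sigma_1,\sigma_2\in G$ and $\sigma_3=\sigma_1\sigma_2$. For $a^i\in V_1^{\sigma_i}$ and $k_i\in\tilde K$, put
$$\tilde g_i=k_i^{-1}\sigma_i\exp(2\pi ia^i)k_i\in\tilde K\rtimes G,$$
and assume that the images $g_i\in\Aut(V)$ satisfy $g_3=g_1g_2$. Then $\tilde g_1\tilde g_2\tilde g_3^{-1}=\exp(2\pi ib)$ for some $b\in V_1$, and $J=V^{(b)}$ is an untwisted module. For $N^i\in\M(\sigma_i)$ and $M^i=(N^i)^{(a^i)}\circ k_i$,
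$$N_{M^1,M^2}^{M^3}=[J\boxtimes N^1\boxtimes N^2:N^3].$$
\end{corollary}

\begin{proof}
The element $\tilde g_1\tilde g_2\tilde g_3^{-1}$ of $\tilde K$ acts trivially on $V$. It is therefore central, and so it is an exponential because $V_1$ is reductive. Use (\ref{inner}) and (\ref{conj}), and move the elements of $\tilde K$ to the left. This gives
$$\bS_W((M^3)')\bS_W(M^2)\bS_W(M^1)=e^{-2\pi ib_0}\,\bS_W((N^3)')\bS_W(N^2)\bS_W(N^1).$$
By (\ref{inner}), $e^{-2\pi ib_0}$ is the scalar $\bS_W(J)/S_{V,W}$. Now apply Theorem \ref{main} in the form (\ref{term}), together with Theorem \ref{GJ} and (\ref{mult}).
\end{proof}

\begin{remark}
Let $V$ be the simple affine vertex operator algebra of a simple Lie algebra at a positive integer level $k$.

(1) Every semisimple automorphism has the form used in Corollary \ref{reduce}, with $\sigma_i$ a diagram automorphism. So the fusion rules for any three semisimple automorphisms with $g_3=g_1g_2$ reduce to those for diagram automorphisms, whether or not they commute or generate a finite group. If $g_1$ is inner, then $J\boxtimes N^1\cong(N^1)^{(b)}$. The multiplicity is then given by the Kac--Walton formula, or by its twisted version \cite{DL} in the types treated there.

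(2) Take $\mathfrak{sl}_2$, $n=1$ and $M^1=V$, so that $\rho$ is any representation of the fundamental group of the closed surface in $PGL_2(\C)$. Put $\varepsilon=1$ if $\rho$ lifts to $SL_2(\C)$, and $\varepsilon=-1$ otherwise. On the module of highest weight $j$ we have $\kappa_W(\rho)=\varepsilon^j$, so
$$\dim\B_\rho(V)=\Big(\frac{k+2}2\Big)^{\ell-1}\sum_{j=0}^k\varepsilon^j\Big(\sin\frac{(j+1)\pi}{k+2}\Big)^{2-2\ell}.$$
These are the Verlinde numbers for rank two bundles of even and of odd degree (cf.\ \cite{Th}). In particular, the factor $\kappa_W(\rho)$ cannot be omitted.
\end{remark}

\begin{corollary}
If $V$ is holomorphic, then there is exactly one irreducible $g$-twisted module for every $g\in\Aut(V)$, and every space $\B_\rho(M^1,\dots,M^n)$ is one dimensional.
\end{corollary}

\begin{proof}
Each $S$-matrix in Theorem \ref{modular} is unitary of size one. Each $\phi_V(g)$ is a root of unity times $g$, so $|\kappa_V(\rho)|=1$. The nonnegative integer (\ref{verlinde}) therefore has absolute value one.
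\end{proof}

\begin{thebibliography}{CKLR}

\bibitem[ADJR]{ADJR} C. Ai, C. Dong, X. Jiao and L. Ren, The irreducible modules and fusion rules for the parafermion vertex operator algebras, Trans. Amer. Math. Soc. 370 (2018).

\bibitem[Ba]{Ba} B. Bakalov, Twisted logarithmic modules of vertex algebras, Comm. Math. Phys. 345 (2016).

\bibitem[BFS]{BFS} L. Birke, J. Fuchs and C. Schweigert, Symmetry breaking boundary conditions and WZW orbifolds, Adv. Theor. Math. Phys. 3 (1999).

\bibitem[BS]{BS} A. Borel and J.-P. Serre, Th\'eor\`emes de finitude en cohomologie galoisienne, Comment. Math. Helv. 39 (1964).

\bibitem[Bu]{Bu} G. Buhl, A spanning set for VOA modules, J. Algebra 254 (2002).

\bibitem[CM]{CM} S. Carnahan and M. Miyamoto, Regularity of fixed-point vertex operator subalgebras, arXiv:1603.05645.

\bibitem[CKLR]{CKLR} T. Creutzig, S. Kanade, A. Linshaw and D. Ridout, Schur--Weyl duality for Heisenberg cosets, Transform. Groups 24 (2019).

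\bibitem[CKM]{CKM} T. Creutzig, S. Kanade and R. McRae, Tensor categories for vertex operator superalgebra extensions, Mem. Amer. Math. Soc. 295 (2024).

\bibitem[DGT]{DGT} C. Damiolini, A. Gibney and N. Tarasca, On factorization and vector bundles of conformal blocks from vertex algebras, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem[DeM]{DeM} T. Deshpande and S. Mukhopadhyay, Crossed modular categories and the Verlinde formula for twisted conformal blocks, arXiv:1909.10799.

\bibitem[DG]{DG} C. Dong and R. Griess, Automorphism groups and derivation algebras of finitely generated vertex operator algebras, Michigan Math. J. 50 (2002).

\bibitem[DLM1]{DLM1} C. Dong, H. Li and G. Mason, Twisted representations of vertex operator algebras, Math. Ann. 310 (1998).

\bibitem[DLM2]{DLM2} C. Dong, H. Li and G. Mason, Modular invariance of trace functions in orbifold theory and generalized moonshine, Comm. Math. Phys. 214 (2000).

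\bibitem[DL]{DL} C. Dong and X. Lin, Twisted Verlinde formula for vertex operator algebras, arXiv:2310.15563.

\bibitem[DM]{DM} C. Dong and G. Mason, Rational vertex operator algebras and the effective central charge, Int. Math. Res. Not. (2004).

\bibitem[DRX]{DRX} C. Dong, L. Ren and F. Xu, On orbifold theory, Adv. Math. 321 (2017).

\bibitem[DH]{DH} J. Du and Y.-Z. Huang, Twisted intertwining operators and tensor products of (generalized) twisted modules, arXiv:2501.15003.

\bibitem[FB]{FB} E. Frenkel and D. Ben-Zvi, Vertex Algebras and Algebraic Curves, second edition, Amer. Math. Soc., 2004.

\bibitem[FS]{FS} E. Frenkel and M. Szczesny, Twisted modules over vertex algebras on algebraic curves, Adv. Math. 187 (2004).

\bibitem[GJ]{GJ} Y. Gu and W. Jiang, Fusion traces, twisted Verlinde formula and holomorphic extensions for vertex operator algebras, arXiv:2612.36349.

\bibitem[Gu]{Gu} B. Gui, Convergence of sewing conformal blocks, arXiv:2011.07450.

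\bibitem[Ha]{Ha} J. Han, Inner derivations and automorphism groups of vertex operator algebras, arXiv:2611.28814.

\bibitem[H1]{H1} Y.-Z. Huang, Vertex operator algebras and the Verlinde conjecture, Commun. Contemp. Math. 10 (2008).

\bibitem[H2]{H2} Y.-Z. Huang, Rigidity and modularity of vertex tensor categories, Commun. Contemp. Math. 10 (2008).

\bibitem[H3]{H3} Y.-Z. Huang, Differential equations and intertwining operators, Commun. Contemp. Math. 7 (2005).

\bibitem[H4]{H4} Y.-Z. Huang, Generalized twisted modules associated to general automorphisms of a vertex operator algebra, Comm. Math. Phys. 298 (2010).

\bibitem[J]{J} W. Jiang, Twisted Verlinde formulae for $C_p\times C_p$ orbifolds of vertex operator algebras, arXiv:2612.25915.

\bibitem[JS]{JS} W. Jiang and J. Sun, Twisted Verlinde formula for finite cyclic orbifolds of vertex operator algebras, arXiv:2611.09016.

\bibitem[KO]{KO} A. Kirillov, Jr. and V. Ostrik, On a $q$-analogue of the McKay correspondence and the ADE classification of $\widehat{\mathfrak{sl}}_2$ conformal field theories, Adv. Math. 171 (2002).

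\bibitem[Li]{Li} H. Li, Local systems of twisted vertex operators, vertex operator superalgebras and twisted modules, Contemp. Math. 193 (1996).

\bibitem[Ma]{Ma} G. Mason, Lattice subalgebras of strongly regular vertex operator algebras, in: Conformal Field Theory, Automorphic Forms and Related Topics, Springer, 2014.

\bibitem[Mc]{Mc} R. McRae, Twisted modules and $G$-equivariantization in logarithmic conformal field theory, Comm. Math. Phys. 383 (2021).

\bibitem[Mi]{Mi} M. Miyamoto, A modular invariance on the theta functions defined on vertex operator algebras, Duke Math. J. 101 (2000).

\bibitem[R]{R} A. Riesen, Associated varieties of finite-group orbifolds, arXiv:2611.03611.

\bibitem[Th]{Th} M. Thaddeus, Conformal field theory and the cohomology of the moduli space of stable bundles, J. Differential Geom. 35 (1992).

\bibitem[V]{V} E. Verlinde, Fusion rules and modular transformations in 2D conformal field theory, Nuclear Phys. B 300 (1988).

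\bibitem[Y]{Y} H. Yamauchi, Modularity on vertex operator algebras arising from semisimple primary vectors, Internat. J. Math. 15 (2004).

\bibitem[Z]{Z} Y. Zhu, Modular invariance of characters of vertex operator algebras, J. Amer. Math. Soc. 9 (1996).

\end{thebibliography}

\end{document}
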